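# Sarnak's conjecture for morphic sequences

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that every morphic sequence is orthogonal to the Möbius function, with ordinary averages. More generally, every substitution subshift is Möbius disjoint. No primitivity, constant-length or Pisot hypothesis is needed.

## 1. Introduction

Let $\zeta$ be a non-erasing substitution on a finite alphabet $B$, and let $T$ be the shift on $B^{\mathbb Z}$. The subshift $X_\zeta$ consists of the sequences all of whose finite factors occur in words $\zeta^n(b)$. Let $X\supset X_\zeta$ be the set where this is required only of the factors of $x_0x_1\cdots$. A *morphic sequence* is a letter-to-letter image of an infinite fixed point $\zeta^\infty(b)$. Allowing erasing morphisms gives the same class [AS, Ch. 7].

Sarnak's conjecture predicts that every zero-entropy sequence is orthogonal to the Möbius function $\mu$. For substitution systems this is Question 8 of Ferenczi, Kułaga-Przymus and Lemańczyk [FKL]. Drmota, Müllner and Spiegelhofer [DMS2] describe the morphic case as wide open.

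**Previous results.** Müllner [M], building on Mauduit and Rivat [MR], settled substitutions of constant length; see also [LM]. For non-constant length, the known cases include:

- systems with discrete spectrum (see [HWY], and [CV] for recent work on Pisot words);
- bounded rank-one constructions [B, ALR];
- substitutions with long repetitions [FM];
- the Zeckendorf sum of digits [DMS1, DMS2].

The logarithmically averaged statement follows from Frantzikinakis and Host [FH]. The recently announced two-point Chowla theorem (see the account in [W]) determines a spectral measure. It therefore does not address Lebesgue spectral components, which substitutions can have. We do not use it.

**New results.** Call a multiplicative function $\mathbf u$ with $|\mathbf u|\le1$ *strongly aperiodic* if, for every Dirichlet character $\chi$,
$$\inf_{|t|\le N}\sum_{p\le N}\frac{1-\operatorname{Re}\mathbf u(p)\overline{\chi(p)}p^{-it}}p\longrightarrow\infty .$$
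The Möbius and Liouville functions have this property [MRT, §1].

**Theorem 1.** *For every $\zeta$, every $f\in C(B^{\mathbb Z})$ and every strongly aperiodic $\mathbf u$,*
$$\sup_{x\in X}\Big|\frac1N\sum_{n\le N}\mathbf u(n)f(T^nx)\Big|\longrightarrow0 .$$
*In particular, $\sum_{n\le N}\mu(n)a_n=o(N)$ for every complex-valued morphic sequence $(a_n)$.*

The theorem rests on a disjointness statement. Call a finite complex measure $\kappa$ on $\mathbb R/\mathbb Z$ *thin* if, for every $\varepsilon>0$ and all large $H$, some union of at most $H^\varepsilon$ arcs of length $1/H$ carries all but $\varepsilon$ of the mass of $|\kappa|$. Atomic measures are thin. Thinness is preserved by sums, absolute continuity, limits in total variation, rotations and the maps $\xi\mapsto q\xi$.

For an ergodic measure $\nu$, let $\mathcal H_0(\nu)$ be the closed subspace of those $f\in L^2(\nu)$ whose spectral measure $\sigma_f$ is thin. Put $\mathcal H_+(\nu)=\mathcal H_0(\nu)^\perp$. If $f\in\mathcal H_+$, no nonzero thin measure is absolutely continuous with respect to $\sigma_f$. Otherwise a nonzero spectral projection of $f$ would lie in $\mathcal H_0$.

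**Theorem 2.** *Let $\nu$ be an ergodic measure on $X_\zeta$, and let $p\ne q$ be primes that are sufficiently large in terms of $\nu$. Let $\rho$ be a $T^p\times T^q$-invariant measure whose marginals are bounded by multiples of $\nu$. Then*
$$\int f(x)\overline{g(y)}\,d\rho=0\qquad(f\in\mathcal H_+(\nu),\ g\in L^2(\nu)).$$

**Method.** Drappeau and Hanna [DH] showed that one can handle digit tiles whose Fourier transforms have no useful pointwise bound. One discards a boundary layer at the scale of the tile and then uses only Parseval's identity. Lemma 8 treats the words $\zeta^k(a)$ in a similar way. It moves the whole problem to the distribution of the *offsets* between two dilated tilings.

Section 3 shows that these offsets spread out, except in one rigid Pisot case. Section 4 shows that spreading forces the correlations to have thin spectrum. Section 5 treats the rigid case, and Section 6 deduces Theorem 1.

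We write $e(t)=e^{2\pi it}$. In Sections 2–5, constants may depend on $\zeta,\nu,p,q$, and $o(1)$ refers to $k\to\infty$ unless stated otherwise.

## 2. Hierarchies and couplings

Call a letter $b$ *bounded* if $|\zeta^n(b)|$ is bounded, and *growing* otherwise. We keep the space $X_\zeta$ but replace $\zeta$ by a sufficiently divisible power, so that:

- $\zeta^2(b)=\zeta(b)$ for every bounded $b$;
- the maps sending a growing letter $a$ to the first, or to the last, growing letter of $\zeta(a)$ are idempotent;
- each irreducible diagonal block of the incidence matrix is $(0)$, or $(1)$, or has all entries at least $2$.

Every factor of a point of $X_\zeta$ now occurs in some $\zeta^n(v)$ with $|v|$ bounded.

A *hierarchy* is a sequence of partitions of $\mathbb Z$ into intervals, called $k$-blocks ($k\ge0$), each with a type in $B$. The $0$-blocks are singletons. A $(k+1)$-block of type $a$ is a union of $k$-blocks whose types spell $\zeta(a)$.

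Hierarchies form a compact shift-invariant space. By compactness, every $x\in X_\zeta$ is the sequence of $0$-types of a hierarchy. So each ergodic measure on $X_\zeta$ lifts to an ergodic random hierarchy. The next lemma is a version of known facts [BKMS, P].

**Lemma 3.** *There are only finitely many non-periodic ergodic measures on $X_\zeta$. For an ergodic lift of one of them, there is a set $A\subset B$ indexing a diagonal block $M$ with entries at least $2$ and Perron eigenvalue $\lambda$, such that the following hold. Call the $k$-blocks with type in $A$ the $k$-tiles.*

*(a) Almost surely, every $k$-tile lies in a $(k+1)$-tile, and every bounded interval lies in some tile.*

*(b) There are positive left and right Perron eigenvectors $l,w$ with $\sum_a l(a)w(a)=1$, and there is $\theta\in(1,\lambda)$, such that $k$-tiles of type $a$ have frequency $\lambda^{-k}w(a)$ and length $\lambda^kl(a)+O(\theta^k)$. The $k$-tiles cover all but $O(\theta^k)$ points of each $(k+1)$-tile.*

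*Proof.* Increasing unions of blocks form a stationary partition of $\mathbb Z$ into intervals. Stationarity excludes half-lines. So either all its intervals are finite, or it is trivial.

In the first case all letters of $x$ are bounded. Let $R_m(a)$ and $L_m(a)$ be the longest suffix and prefix of $\zeta^m(a)$ made of bounded letters. A maximal run of bounded letters in $\zeta^n(v)$ has the form $R_m(a)\zeta^m(v')L_m(b)$. Here $a,b$ are growing, $v'$ is a word of bounded length in bounded letters, and the outer factors may be absent. If $a'$ is the last growing letter of $\zeta(a)$, then
$$R_m(a)=R_1(a')\,\zeta(R_1(a'))^{m-2}\,\zeta(R_1(a))\qquad(m\ge2),$$
and similarly for $L_m$. Every factor of $x$ is therefore a concatenation of boundedly many powers of words of bounded length. Hence the measure is periodic.

In the second case, the type of the $k$-block containing $0$ eventually stays in one irreducible class $A$. By ergodicity $A$ is almost surely constant. This gives (a).

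The frequency vectors of tiles are nonnegative and satisfy $w_k=Mw_{k+1}$. By Perron–Frobenius, $w_k=\lambda^{-k}w$. Put $\ell_k(a)=|\zeta^k(a)|$. The density $\lambda^{-k}\sum_{a\in A} w(a)\ell_k(a)$ of the union of the $k$-tiles increases to $1$. This forces $\lambda>1$ and fixes the normalisation of $w$. So $A$ determines the measure.

Let $r_k(a)$ be the length not covered by $k$-tiles in a $(k+1)$-tile of type $a$. The increments of the density are $\lambda^{-k-1}\sum_a w(a)r_k(a)$, so $r_k=o(\lambda^k)$. Since $r_k$ is a linear recurrence sequence, $r_k=O(\theta^k)$ for some $\theta<\lambda$. Now $\ell_{k+1}=M^{\mathsf T}\ell_k+r_k$ gives (b), after increasing $\theta$. ∎

For periodic $\nu$ we have $\mathcal H_+=0$, and Theorem 2 is trivial. Until Section 6, fix a non-periodic $\nu$ and an ergodic lift. Take $\theta$ larger than the moduli of the other eigenvalues of $M$. Choose $\gamma>0$ such that $l(a)\in\gamma\mathbb Z[\lambda]$ for all $a\in A$.

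**Digits.** A *digit* $\omega$ is an occurrence of a letter $\omega^-\in A$ in a word $\zeta(\omega^+)$, where $\omega^+\in A$. It specifies a $j$-tile inside a $(j+1)$-tile. The distance between their left endpoints is a linear recurrence sequence in $j$, and satisfies
$$\operatorname{pos}_j(\omega)=\gamma\lambda^jd(\omega)+O(\theta^j).\tag{1}$$
Here $\gamma d(\omega)$ is the sum of $l$ over the preceding letters from $A$, so $d(\omega)\in\mathbb Z[\lambda]$.

A point $t$ of a $k$-tile has types $a_j(t)$ and digits $\omega_j(t)$ for $j\ge k$. We compare these with the stationary Markov chain in which $a_j$ has law $w(a)l(a)$ and, given $a_{j+1}=\omega^+$, the digit $\omega_j$ equals $\omega$ with probability
$$P(\omega)=\frac{l(\omega^-)}{\lambda\, l(\omega^+)}.$$
By Lemma 3, the true probability of any string $(\omega_k,\dots,\omega_J)$ is its Markov probability times $1+o(1)$, uniformly in $J$.

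**Couplings.** Normalise the measure $\rho$ of Theorem 2. Lift it to pairs of hierarchies, independently over the two coordinates. Dilate the first hierarchy by $q$ and the second by $p$, so that $x_n$ occupies $[qn,qn+q)$ and $y_n$ occupies $[pn,pn+p)$. Translate both by the same uniformly random integer in $[0,pq)$.

The resulting *coupling* $(\mathcal T,\mathcal T')$ is stationary under $\mathbb Z$. By ergodicity, its marginals are the stationary dilates of our fixed random hierarchy. When convenient we also translate by a uniform element of $[0,1)$, which makes it stationary under $\mathbb R$.

A *$k$-overlap* is a nonempty intersection of a $k$-tile of $\mathcal T$ with a $k$-tile of $\mathcal T'$. Its *offset* is the left endpoint of the first tile minus that of the second. This is an integer of size $O(\lambda^k)$. Let $G$ be the union of the $k$-overlaps, which has density $1-o(1)$. For $t\in G$, let $U_k(t)$ be the offset at $t$, and put $U_k=U_k(0)$.

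**Definition.** The coupling is *diffuse* if for every $\eta>0$ there are $c>0$ and arbitrarily large $n$ with the following property. For all $k\ge k_0(\eta,n)$, every $\mathcal U\subset\mathbb Z$ with $\mathbb P(U_k\in\mathcal U)\ge\eta$ contains at least $2^{cn}$ points at mutual distances at least $2^{-n}\lambda^k$.

## 3. The offsets spread out

Let $(\varphi_j)_{j\ge0}$ be functions from digits to a Euclidean space. Assume that they satisfy a linear recurrence in $j$ and are $O(\theta^j)$. Define $\bar\varphi_0=0$ and
$$\bar\varphi_{j+1}(a)=\sum_{\omega^+=a}P(\omega)\big(\varphi_j(\omega)+\bar\varphi_j(\omega^-)\big),$$
$$\psi_j(\omega)=\varphi_j(\omega)+\bar\varphi_j(\omega^-)-\bar\varphi_{j+1}(\omega^+).\tag{2}$$
Both $\bar\varphi_j$ and $\psi_j$ are linear recurrence sequences of size $O(\theta^j)$. Moreover, $\psi_j$ has mean zero given $\omega^+$.

Put $S_j^2=\sum_{i<j}\max|\psi_i|^2$ and fix $\theta_1\in(\theta,\lambda)$. By the Jordan form, the state vector of a linear recurrence either vanishes eventually or has norm $\asymp j^m\vartheta^j$ for some $m\ge0$, $\vartheta>0$. Hence either $\psi_j\to0$ exponentially, or
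$$S_j\to\infty,\qquad S_j\ll\theta^j,\qquad S_{j+i}\ll\theta_1^iS_j\quad(j\ge j_0,\ i\ge0).\tag{3}$$

We distinguish three cases. Integers $\lambda\ge2$ count as Pisot numbers. For $z\in\mathbb Q(\lambda)$, let $z^*$ be the vector of its images under the non-identity embeddings.

**(A)** *$\lambda$ is not Pisot.* Take $\varphi_j=(\lambda^jd)^*$. There are two digits with the same $\omega^\pm$ and different values of $d$. The difference of $\psi_j$ at these digits does not tend to zero. So (3) holds.

**(B)** *$\lambda$ is Pisot, and (3) holds for $\varphi_j=\operatorname{pos}_j-\gamma\lambda^jd$.*

**(C)** *$\lambda$ is Pisot, and $\psi_j\to0$ exponentially for $\varphi_j=\operatorname{pos}_j-\gamma\lambda^jd$.*

**Proposition 4.** *In cases (A) and (B), the coupling is diffuse.*

Let $k$ be large. For $j\ge k$, put $\chi_j=\psi_{j-k}$ in case (A) and $\chi_j=\psi_j$ in case (B). Let
$$v_j^2=\sum_{k\le i<j}\max|\chi_i|^2 .$$
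Call $j$ *admissible* if $j\ge k+j_0$ in case (A), or if $S_j\ge2S_k$ in case (B). For admissible $j$ we have $v_{j+i}\ll\theta_1^iv_j$, uniformly in $k$.

On the $k$-tiles of a hierarchy, define $\Phi$ up to an additive constant by the finite sum
$$\Phi(t)-\Phi(t')=\sum_{j\ge k}\big(\chi_j(\omega_j(t))-\chi_j(\omega_j(t'))\big).$$
On $G$, put $\Psi=q\Phi_{\mathcal T}-p\Phi_{\mathcal T'}$. The next lemma says that the two terms cannot cancel. The reason is that $\Phi$ grows sublinearly and $p\ne q$.

**Lemma 5.** *There are $W>0$ and $c_0\in(0,1)$ such that, for every $\varepsilon>0$, there is $K$ with the following property. Let $k$ be large, $j$ admissible, $I$ a fixed interval of length $W\lambda^j$, and $t$ uniform in $I$. With probability at least $1-\varepsilon$, we have $t\in G$ and*
$$\big|\{t'\in I\cap G:\ c_0v_j<|\Psi(t')-\Psi(t)|\le Kv_j\}\big|\ge c_0|I|.$$

*Proof. Step 1: moments.* Work first with one undilated hierarchy. On a $J$-tile, $\Phi$ is a constant plus $\Phi_J=\sum_{k\le i<J}\chi_i(\omega_i)$. Under the Markov law, read from the top level down, this is a sum of martingale differences. By Burkholder's inequality,
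$$\mathbb E(|\Phi_J|^4\mid a_J)\ll v_J^4.$$
Every digit has positive stationary probability, so $\mathbb E(|\Phi_J|^2\mid a_J)\gg v_J^2$ for at least one value of $a_J$.

Let $\Delta_s=|\Phi(s)-\Phi(0)|$, read as $0$ if either point is outside the $k$-tiles. Suppose $0\le s\le R\lambda^j$. Outside an event of probability $O(R\lambda^{-i})$, the interval $[0,s]$ contains no endpoint of a $(j+i)$-tile. In that case $\Delta_s\le|\Phi_{j+i}(s)|+|\Phi_{j+i}(0)|$. Thus
$$\mathbb P(\Delta_s>Kv_j)\ll R\lambda^{-i}+\theta_1^{2i}K^{-2}\qquad(i\ge0).\tag{4}$$

*Step 2: a scale that distinguishes $p$ from $q$.* Put
$$\Gamma(s)=\mathbb E\min\Big(1,\frac{\lambda^j\Delta_s}{s\,v_j}\Big).$$
The argument for (4) gives $\Gamma(R\lambda^j)\ll R\lambda^{-i}+\theta_1^i/R$. Choosing $(\lambda\theta_1)^i\asymp R^2$, we see that $\Gamma(R\lambda^j)\to0$ as $R\to\infty$, uniformly in $j$ and $k$.

On the other hand, apply the Paley–Zygmund inequality with the moment bounds of Step 1. For some type of $j$-tile, two independent uniform points of the tile have $\Phi$-values at distance $\gg v_j$ with probability $\gg1$. Hence, for suitable constants $c$ and $C$,
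$$\int_0^{C\lambda^j}\mathbb P(\Delta_s\ge cv_j)\,ds\gg\lambda^j .$$
So $\Gamma(s_0)\gg1$ for some $s_0\asymp\lambda^j$.

Along the geometric progression that starts at $s_0$ and has ratio $\max(p/q,q/p)$, the function $\Gamma$ loses half its value in boundedly many steps. Therefore some $s\asymp\lambda^j$ satisfies
$$|\Gamma(s/q)-\Gamma(s/p)|\ge c_1,$$
where $c_1>0$ is a constant.

*Step 3: averaging over $I$.* Put
$$Y(t)=\min\Big(1,\frac{q\lambda^j\,|\Phi_{\mathcal T}(t+s)-\Phi_{\mathcal T}(t)|}{s\,v_j}\Big),$$
read as $0$ where undefined. Define $Y'$ in the same way from $p$ and $\mathcal T'$. Their means are $\Gamma(s/q)$ and $\Gamma(s/p)$.

Inside a $(j+L)$-tile, $Y$ is determined by the type and the position, except within distance $s$ of the right end. With probability $1-o(1)$, these tiles cover all but $o(|I|)$ of $I$. By Lemma 3(a), their types spell a word in the language of the primitive substitution induced on $A$. Letter frequencies in long words of that language converge uniformly, and the limits are proportional to $w$.

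Take $L$ large and then $W$ large. With probability $1-o(1)$, the averages of $Y$ and $Y'$ over $I$ are then within $c_1/4$ of their means. In that event $|Y-Y'|\ge c_1/4$ on a proportion at least $c_1/4$ of $I$. With probability $1-o(1)$, a proportion $c_1/8$ remains after we also require $t,t+s\in I\cap G$. For these $t$,
$$|\Psi(t+s)-\Psi(t)|\ge s\lambda^{-j}v_j\,|Y(t)-Y'(t)|\gg v_j .$$

Given any vector $y$, one of $\Psi(t)$ and $\Psi(t+s)$ is at distance $\gg v_j$ from $y$. So, for a small constant $c_0$ and simultaneously for all $y$, we have $|\Psi-y|>c_0v_j$ on a proportion at least $2c_0$ of $I$. Take $y=\Psi(t)$. The upper bound $Kv_j$ follows from (4) and Markov's inequality. ∎

**Lemma 6.** *For every $\varepsilon>0$ there are $D>1$ and $c>0$ with the following property. For $n\ge1$, large $k$ and admissible $j$, there are an interval $I$ and a random set $G'\subset I\cap G$ such that $\mathbb E|G'|\ge(1-\varepsilon)|I|$, $\operatorname{diam}\Psi(G')\le D^nv_j$, and*
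$$\big|\{t'\in G':|\Psi(t')-\Psi(t)|\le cv_j\}\big|\le2^{-cn}|I|\qquad(t\in G').$$
*In case (A) with $j=k+j_0$, the ratio $|I|/\lambda^k$ is independent of $k$.*

*Proof.* It suffices to prove this with $O(\varepsilon)$ in place of $\varepsilon$. Take $K$ from Lemma 5. Let $j_1=j$, and let $j_{i+1}$ be minimal with $c_0v_{j_{i+1}}/2\ge(K+1)v_{j_i}$. Then $v_{j_{i+1}}\ll_\varepsilon v_{j_i}$.

Let $|I|=W\lambda^{j_n}/\varepsilon$. Let $\pi$ be the image under $\Psi$ of the measure $dt/|I|$ on $I\cap G$.

Fix $i$, and write $v=v_{j_i}$ and $r=c_0v/2$. Cut $I$ into intervals of length $W\lambda^{j_i}$ and a remainder. Call $t$ *good* if the conclusion of Lemma 5 holds for $t$ in its interval. Split $\pi=\pi_{\rm good}+\pi_{\rm bad}$ accordingly, so that $\mathbb E\|\pi_{\rm bad}\|\le2\varepsilon$.

Suppose an interval contains a good $t$ with $\Psi(t)\in B(y,r)$. Then $\Psi$ sends a proportion at least $c_0$ of that interval into $B(y,(K+1)v)\setminus B(y,r)$. Hence
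$$\pi(B(y,(K+1)v))\ge\pi(B(y,r))+c_0\,\pi_{\rm good}(B(y,r)).$$
A ball of radius $r$ is covered by boundedly many sets of diameter less than $r$. By Fubini's theorem,
$$\int\frac{\pi_{\rm bad}(B(y,r))}{\pi(B(y,r))}\,d\pi(y)\ll\|\pi_{\rm bad}\|.$$
So, for $y=\Psi(t)$ and outside an event of probability $O(\varepsilon)$,
$$\pi(B(y,(K+1)v))\ge(1+c_0/2)\,\pi(B(y,r)).$$

By Markov's inequality, with probability $1-O(\varepsilon)$ this holds for at least half of the indices $i$. The balls are nested, so in that event
$$\pi\big(B(\Psi(t),c_0v_j/2)\big)\le(1+c_0/2)^{-n/2}.$$
Let $t_0$ be the left endpoint of $I$. By (4), with probability $1-O(\varepsilon)$ we also have $t_0\in G$ and $|\Psi(t)-\Psi(t_0)|\ll_\varepsilon v_{j_n}$. Let $G'$ be the set of $t$ satisfying both conclusions. ∎

*Proof of Proposition 4.* For $t,t'\in G$ and a function $F$ on digits, write
$$\partial_jF=q\big(F(\omega_j(t))-F(\omega_j(t'))\big)-p\big(F(\omega'_j(t))-F(\omega'_j(t'))\big),$$
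where $\omega_j$ refers to $\mathcal T$ and $\omega'_j$ to $\mathcal T'$. Then
$$U_k(t)-U_k(t')=\sum_{j\ge k}\partial_j\operatorname{pos}_j .$$
Put $z=\sum_{j\ge k}\lambda^{j-k}\partial_jd\in\mathbb Z[\lambda]$. If $z\ne0$, its field norm has absolute value at least $1$.

Fix $\varepsilon=\eta/4$ and $n$, and let $k$ be large. We claim that we can choose $j$ in Lemma 6, and reduce $\mathbb E|G'|$ by at most $\varepsilon|I|$, so that for $t,t'\in G'$
$$|U_k(t)-U_k(t')|\le2^{1-D'n}\lambda^k\ \Longrightarrow\ |\Psi(t)-\Psi(t')|\le cv_j .\tag{5}$$
Here $D'$ is an integer independent of $n$ and $k$.

In case (A), take $j=k+j_0$. For some $J=k+O_{n,\varepsilon}(1)$, with probability at least $1-\varepsilon$ the interval $I$ lies in a single $J$-tile of each hierarchy. Otherwise replace $G'$ by the empty set. By (1), (2) and $\bar\varphi_0=0$,
$$U_k(t)-U_k(t')=\gamma\lambda^kz+o(\lambda^k),\qquad z^*=\Psi(t)-\Psi(t')=O(D^n).$$
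So either $z=0$ or $|z|\gg D^{-n\deg\lambda}$. This proves (5).

In case (B), the Pisot property gives $z^*=O(1)$. So $z=0$ or $|z|\ge\delta$, for a constant $\delta>0$. By (2),
$$U_k(t)-U_k(t')=\gamma\lambda^kz+\Psi(t)-\Psi(t')+O(\theta^k).$$
Take $j$ maximal with $D^nv_j\le\gamma\delta\lambda^k/2$. By (3), for large $k$ this $j$ is admissible and $v_j\gg D^{-n}\lambda^k$. For large $D'$, the hypothesis of (5) forces $z=0$, and the conclusion follows.

Now suppose $\mathbb P(U_k\in\mathcal U)\ge\eta$. Let $N$ be the size of a maximal $2^{-D'n}\lambda^k$-separated subset of $\mathcal U$. Stationarity, (5) and Lemma 6 give $\eta\le2\varepsilon+N2^{-cn}$. Hence $N\ge\eta2^{cn-1}$. This is diffuseness, with $D'n$ in the role of $n$. ∎

## 4. Diffuse couplings have thin correlations

Given $f,g\in L^2(\nu)$, put $\alpha_m=f(T^nx)$ if $m$ is the left endpoint of the cell occupied by $x_n$, and $\alpha_m=0$ otherwise. Define $\beta_m$ from $g$ and $y$ in the same way. These sequences are jointly stationary. Their cross-spectral measure $\kappa$ is defined by
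$$\mathbb E\,\alpha_m\overline{\beta_0}=\int e(m\xi)\,d\kappa(\xi).$$

**Proposition 7.** *If the coupling is diffuse, then $\kappa$ is thin.*

This proves Theorem 2 in cases (A) and (B). Indeed, $\kappa$ is absolutely continuous with respect to the spectral measure of $\alpha$, whose image under $\xi\mapsto q\xi$ is $\sigma_f/q$. If $f\in\mathcal H_+$, thinness forces $\kappa=0$. Then
$$\int f\otimes\bar g\,d\rho=pq\,\mathbb E\,\alpha_0\overline{\beta_0}=0.$$

We have $\|\kappa\|\le\|f\|_2\|g\|_2$. So, in proving Proposition 7, we may assume that $f$ and $g$ depend on finitely many letters and are bounded by $1$. Assume $\kappa\ne0$ and put $\mathsf m=|\kappa|/\|\kappa\|$.

### The Parseval step

**Lemma 8.** *For every $\varepsilon>0$ there is $\eta>0$ with the following property. For all large $k$ there is a set $E_k$ with $\mathsf m(E_k)\le\varepsilon$ such that, whenever $\mathsf m(Q)>0$ and $\mathsf m(Q\cap E_k)\le\mathsf m(Q)/2$, some integer $u_0$ satisfies*
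$$\mathbb P\Big(\Big|\frac1{\mathsf m(Q)}\int_Qe\big((U_k-u_0)\xi\big)\,d\mathsf m(\xi)\Big|\ge\eta\Big)\ge\eta .$$

*Proof.* It suffices to obtain $\mathsf m(E_k)\ll_\kappa\sqrt\varepsilon$ for small $\varepsilon$.

Let $F(\xi)=\sum_m c_me(m\xi)$ have degree at most $\varepsilon\lambda^k$ and satisfy $|F|\le1$. Put $(F*\alpha)_n=\sum_m c_m\alpha_{n+m}$. Then
$$\int F\,d\kappa=\mathbb E\,(F*\alpha)_0\overline{\beta_0},\qquad\mathbb E|(F*\alpha)_0|^2\le1 .$$

Retain the $k$-overlaps of length at least $\varepsilon\lambda^k$. The *core* of such an overlap is what remains after removing length $2\varepsilon\lambda^k$ at each end. Overlaps have frequency $O(\lambda^{-k})$, so the complement of the cores has density $O(\varepsilon)$. By Cauchy–Schwarz it contributes $O(\sqrt\varepsilon)$.

Let $\alpha^a$ be the restriction of $\alpha$ to a $k$-tile of type $a$, translated to start at $0$. Set its $O(1)$ values near the ends to zero, so that it depends only on $a$ and $k$. Define $\beta^b$ similarly.

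On a core, we may replace $\alpha$ and $\beta$ by the corresponding translates of $\alpha^a$ and $\beta^b$. Extending the sum from the core to all of $\mathbb Z$ then adds $O(\varepsilon\lambda^k)$ nonzero terms. Since $\|F*\alpha^a\|_{\ell^2}\ll\lambda^{k/2}$, this costs $O(\sqrt\varepsilon\lambda^k)$ per overlap.

Let $\pi_{ab}(u)$ be $\lambda^k$ times the frequency of retained overlaps with types $a,b$ and offset $u$. Write $\widehat h(\xi)=\sum_n h(n)e(-n\xi)$. We have shown that
$$\int F\,d\kappa=\sum_{a,b}\int_0^1F\,\widehat{\pi_{ab}}\;\lambda^{-k}\,\widehat{\alpha^a}\,\overline{\widehat{\beta^b}}\,d\xi+O(\sqrt\varepsilon).$$
By Parseval, $\lambda^{-k}\int|\widehat{\alpha^a}\widehat{\beta^b}|\ll1$. This is the only Fourier information on the tiles that we use. It gives
$$\Big|\int F\,d\kappa\Big|\ll\max_{a,b}\|F\,\widehat{\pi_{ab}}\|_\infty+\sqrt\varepsilon .\tag{6}$$

Let $\Sigma=\{\xi:\max_{a,b}|\widehat{\pi_{ab}}(\xi)|\ge\sqrt\varepsilon\}$ and $r=\varepsilon^{-2}\lambda^{-k}$. Put $E_k=\{\xi:\operatorname{dist}(\xi,\Sigma)>r\}$.

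Choose a trigonometric polynomial $F_0$, independent of $k$, with $|F_0|\le1$ and $\|F_0\kappa-|\kappa|\|\le\varepsilon$. Let $F_1$ be the indicator of $\{\operatorname{dist}(\cdot,\Sigma)>r/2\}$ convolved with the Fejér kernel of degree $\lfloor\varepsilon\lambda^k/2\rfloor$. Then $0\le F_1\le1$, with $F_1=O(\varepsilon)$ on $\Sigma$ and $F_1=1-O(\varepsilon)$ on $E_k$. Taking $F=F_0F_1$ in (6) gives $|\kappa|(E_k)\ll\sqrt\varepsilon$.

The functions $\widehat{\pi_{ab}}$ are $O(\lambda^k)$-Lipschitz. So the nonnegative polynomial
$$R(\xi)=\lambda^k\int_{-2r}^{2r}\sum_{a,b}|\widehat{\pi_{ab}}(\xi+t)|^2\,dt$$
is $\gg_\varepsilon1$ outside $E_k$. Also $\pi_{ab}(u)\le\varepsilon^{-1}\mathbb P(U_k=u)$. Hence the coefficient of $R$ at $u$ is $O_\varepsilon(\mathbb P(U_k-U_k'=u))$, where $U_k'$ is an independent copy of $U_k$. Averaging $R$ over $Q$ gives
$$\mathbb E\,\Big|\frac1{\mathsf m(Q)}\int_Qe\big((U_k-U_k')\xi\big)\,d\mathsf m\Big|\gg_\varepsilon1,$$
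where the expectation is over the event that both offsets are defined. Fix a suitable value $u_0$ of $U_k'$. ∎

### Proof of Proposition 7

The argument is a martingale form of the Dolgopyat-type uncertainty principle of Dyatlov and Jin [DJ]. Suppose that $\mathsf m$ is not thin. Let $\mathcal D_i$ be the partition of $[0,1)$ into dyadic cells of length $2^{-i}$, and put
$$V_i=4^i\operatorname{Var}_{\mathsf m}(\xi\mid\mathcal D_i)\le1 .$$

*Step 1: many scales are active.* Suppose that $\int V_i\,d\mathsf m\to0$ in the Cesàro sense. By Chebyshev's inequality, for each $L$ the conditional entropies $H(\mathcal D_{i+L}\mid\mathcal D_i)$ have upper Cesàro limit at most $\log3$. Hence $H(\mathcal D_N)=o(N)$. All but $o(1)$ of the mass then lies in cells of $\mathcal D_N$ of mass at least $2^{-\varepsilon N}$. So $\mathsf m$ is thin, contrary to assumption.

We can therefore fix $\tau>0$ and a sequence $N\to\infty$ along which $N^{-1}\sum_{i<N}\mathsf m(V_i\ge\tau)$ has a positive limit. Call $i$ *active* for $\xi$ if $V_i(\xi)\ge\tau$. Let $g_i\le\infty$ be the distance from $i$ to the next active index. After passing to a subsequence, the limits
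$$b(m)=\lim_N\frac1N\int\sum_{i<N,\ i\text{ active}}\min(g_i,m)\,d\mathsf m$$
exist for all $m\ge1$. They are nondecreasing in $m$, from $b(1)>0$ to a limit $b_\infty\le1$.

Apply Lemma 8 with $\varepsilon=b(1)/8$ to obtain $\eta$. Let $c$ be the diffuseness constant for this $\eta$.

*Step 2: choice of a cell.* For an integer $C$, call $j$ *idle* for $\xi$ if none of $j+2,\dots,j+C+1$ is active. We count the pairs $(i,j)$ with $i<N$ active and $j\in[i,i+2n)$ idle.

Assign $j$ to the last active index $i'\le j+1$. At most $\min(g_{i'},2n+1+C)-\min(g_{i'},C)$ values of $j$ are assigned to $i'$. Each $j$ occurs in at most $2n$ pairs. So, as $N\to\infty$, the mean number of pairs is at most
$$2nN\big(b_\infty-b(C)+o(1)\big).$$

Fix $C$ with $32(b_\infty-b(C))/(c\eta)<b(1)/4$. Let $n$ be one of the large integers supplied by diffuseness. For each $i$, let $k=k(i)$ be minimal with $\lambda^k\ge2^{i+n}$. We claim that there are arbitrarily large $i$ and cells $Q\in\mathcal D_i$ of positive mass such that:

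1. $\mathsf m(Q\cap E_k)\le\mathsf m(Q)/2$;
2. with conditional probability at least $1-\eta/8$ on $Q$, at most $cn/2$ indices in $[i,i+2n)$ are idle.

Indeed, on average over $i<N$, the active cells have mass $b(1)+o(1)$. Those failing condition 1 have mass at most $b(1)/4$. By Markov's inequality, those failing condition 2 have average mass at most $b(1)/4+o(1)$.

Fix such a cell $Q$ with $i$ large. Lemma 8 and diffuseness give a set $\mathcal U$ of at least $2^{cn}$ integers, with mutual distances in $[2^i,2^{i+2n})$, such that
$$|\mathbb E_{\mathsf m}(e(u\xi)\mid Q)|\ge\eta\qquad(u\in\mathcal U).$$

*Step 3: martingales.* From now on condition $\mathsf m$ on $Q$. Choose $L$ and $\varepsilon'>0$, independent of $n$, such that
$$2(2\varepsilon'+4\cdot2^{-L})/\eta<2^{1-C}\sqrt\tau .\tag{7}$$
For $u\in\mathcal U$ and $h\ge i$, put $M^u_h=\mathbb E(e(u\xi)\mid\mathcal D_h)$. By optional stopping, with probability at least $\eta/2$ we have $|M_h^u|\ge\eta/2$ for all $h\ge i$.

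By orthogonality, $\sum_{h\ge i}\mathbb E|M^u_{h+L}-M^u_h|^2\le L$. So, with probability at least $1-\eta/8$, the set
$$J_u(\xi)=\{h\ge i:\ \mathbb E(|M^u_{h+L}-M^u_h|^2\mid\mathcal D_h)>\varepsilon'^2\}$$
has at most $8L/(\eta\varepsilon'^2)$ elements.

By Fubini's theorem, some $\xi$ has at most $cn/2$ idle indices in $[i,i+2n)$ and satisfies both properties for at least $\eta|\mathcal U|/4$ values of $u$. Among these $u$, pigeonhole the set $J_u(\xi)\cap[i,i+2n+C]$. We obtain $\mathcal U'\subset\mathcal U$ with
$$|\mathcal U'|\ge2^{cn}n^{-O(1)}\tag{8}$$
on which this set equals a fixed set $J$ of size $O(1)$.

*Step 4: contradiction.* Take distinct $u,u'\in\mathcal U'$. Put $s=u-u'$ and $j=\lfloor\log_2|s|\rfloor$. Suppose some $h\in[j+2,j+C+1]\setminus J$ is active for $\xi$. Then $2^{h-C-1}\le|s|<2^{h-1}$.

On the cell of $\mathcal D_h$ containing $\xi$, we have
$$|M^u_{h+L}-e(s\,\cdot)M^{u'}_{h+L}|\le4\cdot2^{-L}.$$
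Hence, in the normalised $L^2$ norm of this cell,
$$\|M_h^u-e(s\,\cdot)M_h^{u'}\|\le2\varepsilon'+4\cdot2^{-L}.$$
Both $M_h^u$ and $M_h^{u'}$ are constant on the cell. So the standard deviation of $e(s\,\cdot)$ there is at most the left side of (7).

But $|e(t)-1|\ge4|t|$ for $|t|\le1/2$. So this standard deviation is at least $4|s|2^{-h}\sqrt\tau\ge2^{1-C}\sqrt\tau$, which contradicts (7).

Thus $j$ is idle or lies within $C+1$ of $J$. The mutual distances in $\mathcal U'$ therefore fall in at most $cn/2+O(1)$ dyadic ranges. A set of reals whose distances fall in $m$ dyadic ranges has at most $2^m$ points, by bisection and induction on $m$. This contradicts (8) for large $n$. ∎

## 5. The rigid Pisot case

We now prove Theorem 2 in case (C). The first two steps are versions of known results on changing tile lengths [CS] and on Pisot tiling spaces [BK].

### A self-similar model

Let $\Omega$ be the space of hierarchies of $\mathbb R$, indexed by all $k\in\mathbb Z$, with these properties:

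- a $k$-tile of type $a\in A$ has length exactly $\lambda^kl(a)$;
- tiles subdivide according to the substitution induced on $A$;
- the tiles containing $0$ exhaust $\mathbb R$.

Let $a_k$ be the type of the $k$-tile containing $0$, and let $t_k$ be the distance from its left endpoint to $0$. The pair $(a_k,t_k)$ determines all lower pairs, and the sequence of pairs determines the point. Let $h_t$ be the translation flow.

In the unit suspension of our random hierarchy, let $\tilde t_k$ be the analogous distance. For large $k$, put
$$t_k=\tilde t_k-\bar\varphi_k(a_k)+\sum_{j\ge k}\psi_j(\omega_j).$$
By (2), $t_{k+1}-t_k=\gamma\lambda^kd(\omega_k)$, and $t_k-\tilde t_k=O(\theta^k)$. By Borel–Cantelli, the origin is eventually at distance at least $\theta_1^k$ from the ends of its $k$-tile. So these data define a point of $\Omega$. The map is equivariant and injective, so it identifies the suspension with $(\Omega,m,h_t)$ for some invariant probability $m$.

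The frequency argument of Lemma 3 shows that $m$ is the only invariant probability on $\Omega$. Hence dilation by $\lambda$, denoted $\mathsf D$, preserves $m$. It is invertible and satisfies $\mathsf Dh_t=h_{\lambda t}\mathsf D$. Rescale time so that $\gamma=1$.

### Finite fibres

Let $E_0=\mathbb Z[\lambda,\lambda^{-1}]$. Since $\lambda$ is Pisot, for $\alpha\in E_0$ the limit $e_\alpha=\lim_ke(\alpha t_k)$ exists. It is an eigenfunction with eigenvalue $\alpha$. Moreover, $e_\alpha\circ\mathsf D=e_{\lambda\alpha}$, and for some $\vartheta<1$,
$$e_{\lambda^n}=e(\lambda^nt_0)+O(\vartheta^n)\qquad(n\ge0).\tag{9}$$
For any fixed implied constant there is $\delta>0$ such that
$$e(\lambda^nu)=1+O(\vartheta^n)\ \text{ for all }n\ge0\quad\Longrightarrow\quad u=0\ \text{ or }\ |u|\ge\delta.\tag{10}$$
Indeed, for small $u\ne0$, some large $n$ has $1/(4\lambda)\le\lambda^n|u|\le1/4$.

By (9) and (10), $(a_0,t_0)$ takes boundedly many values on each fibre of $(e_\alpha)_{\alpha\in E_0}$. Applying $\mathsf D^{-k}$ gives the same bound for every $(a_k,t_k)$. So the fibres have bounded cardinality.

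We use the following observation twice.

**(F)** If an ergodic flow is an at most $r$-to-one extension of the rotation on $\widehat{E'}$, then $E'$ has index at most $r$ in its eigenvalue group.

To see this, note that the conditional measures of the Kronecker factor over $\widehat{E'}$ are Haar measures on cosets, and they are carried by at most $r$ points.

Let $E\subset\mathbb R$ be the eigenvalue group of $\Omega$, and let $\pi:\Omega\to Z=\widehat E$ be the Kronecker factor. We write the flow on $Z$ as $z\mapsto z+t$. By (F), $[E:E_0]<\infty$. Hence the $p$-torsion subgroup $Z[p]=\widehat{E/pE}$ is finite. Taking field norms shows that a nonzero element of $E$ lies in $pE$ for only finitely many primes $p$. So $Z[p]$ equidistributes in $Z$ as $p\to\infty$.

By Rokhlin's theorem, $\Omega\cong Z\times\{1,\dots,r\}$ with the uniform measure, and the flow acts on the second coordinate by permutation matrices $C_t(z)$.

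For $\tau\in Z$, let $m_\tau$ be the self-joining that is relatively independent over the relation $\pi(y)=\pi(x)+\tau$. Then $m\times m=\int m_\tau\,d\tau$ is the ergodic decomposition of the product flow. In particular, $m_\tau$ is ergodic for almost every $\tau$. We need ergodicity at torsion points.

**Lemma 9.** *The proportion of $\tau\in Z[p]$ for which $m_\tau$ is not ergodic tends to $0$ as $p\to\infty$.*

*Proof.* Under $m_\tau$, each ratio $e_\alpha(y)/e_\alpha(x)$ is constant. By (9) and (10), $t_0(y)-t_0(x)$ almost surely lies in a $\delta$-separated set, with $\delta$ independent of $\tau$. Put
$$\mathbf c_k(x,y)=\big(a_k(x),\,a_k(y),\,t_k(y)-t_k(x)\big).$$
Let $\mathcal P$ be the finite partition of $\Omega$ according to $a_0$ and $\lfloor2t_0/\delta\rfloor$. Then $\mathbf c_0$ is $m_\tau$-almost surely constant on each cell of $\mathcal P\times\mathcal P$.

Let $\mathcal K$ be the set of $\tau$ for which some union of these cells is flow-invariant modulo $m_\tau$ and has measure in $[r^{-2},1-r^{-2}]$. Translation is continuous in $L^2(Z)$, so the $m_\tau$-measure of a measurable rectangle is continuous in $\tau$. Hence $\mathcal K$ is closed. It is Haar-null, since $m_\tau$ is not ergodic for $\tau\in\mathcal K$. By equidistribution, the proportion of $Z[p]$ lying in $\mathcal K$ tends to $0$.

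It remains to show that $\tau\in\mathcal K$ whenever $\tau\in Z[p]$ and $m_\tau$ has a nontrivial invariant set $V$. The number of points of $V$ above $z\in Z$ is constant. So $m_\tau(V)$ is a multiple of $r^{-2}$, and $m_\tau$ has only finitely many invariant sets.

The map $\mathsf D$ induces an affine automorphism of $Z$, whose linear part permutes $Z[p]$. So some power $(\mathsf D\times\mathsf D)^N$ preserves both $m_\tau$ and $V$.

Approximate $1_V$ in $L^1(m_\tau)$ by a function of the pairs $(a_k,t_k)$ of $x$ and $y$, with $k$ large. Average this function along the orbit segment on which both $k$-tiles stay the same. This averaging is an $L^1$ contraction, it fixes $1_V$, and it produces a function of $\mathbf c_k$. So the distance from $1_V$ to the functions of $\mathbf c_k$ tends to $0$.

When $N\mid k$, dilation shows that this distance equals the distance to the functions of $\mathbf c_0$. Thus $1_V$ is a function of $\mathbf c_0$, and $\tau\in\mathcal K$. ∎

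### Joinings of two speeds

Let $q>r^2$, and let $p\ne q$ be large. Consider an ergodic measure for $h_{pt}\times h_{qt}$ with both marginals equal to $m$. Its projection to $Z\times Z$ is Haar measure on a coset
$$\{(pz+z_1,\ qz+z_2):z\in Z\}.$$
This parametrisation is injective, because $p$ and $q$ are coprime.

Write the conditional law of the two fibre coordinates, given $z$, as $r^{-2}+R(z)_{ii'}$. Functions orthogonal to the Kronecker factor have continuous spectrum, so they are orthogonal to all functions of $z$. Hence the rows and columns of $R(z)$ sum to zero. Invariance gives
$$R(z+t)=C_{pt}(pz+z_1)\,R(z)\,C_{qt}(qz+z_2)^{\mathsf T}.$$
In particular, the Hilbert–Schmidt norm of $R$ is almost surely constant. We show that it is zero.

For $\tau\in Z[p]$, put $N_\tau(z)=R(z)^{\mathsf T}R(z+\tau)$. The two factors $C_{pt}$ cancel, and
$$N_\tau(z+t)=C_{qt}(qz+z_2)\,N_\tau(z)\,C_{qt}(qz+z_2+q\tau)^{\mathsf T}.$$
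So $N_\tau(z)_{ii'}$ is an invariant function on the $Z[q]$-extension of $(m_{q\tau},\,h_{qt}\times h_{qt})$ defined by $z\mapsto qz+z_2$.

Suppose $m_{q\tau}$ is ergodic, and decompose this function according to the characters of $Z[q]$. Consider a nonzero component belonging to the class of $\alpha$ in $E/qE$. Dividing it by the character $\alpha$ of $Z$ gives an eigenfunction of $(m_{q\tau},\,h_t\times h_t)$ with eigenvalue $-\alpha/q$. Since $q$ is a prime larger than $r^2$, (F) forces $\alpha\in qE$.

Thus $N_\tau$ descends to an invariant function for $m_{q\tau}$, and so it is constant. Its entries sum to zero, so $N_\tau=0$.

By Lemma 9, for large $p$ a random choice gives $\tau_0,\dots,\tau_r\in Z[p]$ such that $m_{q(\tau_j-\tau_i)}$ is ergodic for all $i<j$. For almost every $z$, the column spaces of the $r+1$ matrices $R(z+\tau_i)$ are then pairwise orthogonal in $\mathbb R^r$. One of them must be zero. Hence $R=0$.

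By ergodic decomposition, $F\otimes\overline{F'}$ has integral zero in every joining of $h_{pt}$ and $h_{qt}$, whenever $F,F'\in L^2(m)$ and $F$ is orthogonal to the Kronecker factor.

Our coupling, made stationary under $\mathbb R$, is such a joining. In suspension coordinates, take
$$F=f(x)1_{[0,1/q)}(s),\qquad F'=g(y)1_{[0,1/p)}(s').$$
If $f\in\mathcal H_+$, then $\sigma_f$ has no atoms, so $F$ is orthogonal to all eigenfunctions. The integral of $F\otimes\overline{F'}$ equals $(pq)^{-1}\int f\otimes\bar g\,d\rho$. This completes the proof of Theorem 2. ∎

## 6. Proof of Theorem 1

Take any sequence $N\to\infty$ and any points $x=x^{(N)}\in X$. Pass to a subsequence along which the empirical measures converge to some $\bar\nu$, and along which
$$\Lambda(g)=\lim\frac1N\sum_{n\le N}\mathbf u(n)g(T^nx)$$
exists for all continuous $g$. We must show that $\Lambda=0$.

We have $|\Lambda(g)|\le\|g\|_{L^2(\bar\nu)}$, so $\Lambda$ extends to $L^2(\bar\nu)$. The measure $\bar\nu$ is invariant and carried by $X_\zeta$. By Lemma 3 it is a countable combination of ergodic measures.

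Fix one of these measures, $\nu$. Extend functions in $L^2(\nu)$ by zero outside the set of $\nu$-generic points. It suffices to show that $\Lambda$ vanishes on $\mathcal H_0(\nu)$ and on $\mathcal H_+(\nu)$.

### The thin part

As in [HWY], we use the power saving of Matomäki, Radziwiłł and Tao. Lemma 2.2 and Theorem 2.3 of [MRT], with $W=H^\delta$, give the following.

> Let $\mathbf u$ be strongly aperiodic and let $0<\delta<1/250$. For $H\ge H_0(\delta)$ and $N\ge N_0(\mathbf u,\delta,H)$, there is a set $\mathcal S\subset[1,N]$, omitting $O(\delta N)$ integers, such that
> $$\sup_\xi\int_{\mathbb R}\Big|\sum_{y\le n\le y+H}1_{\mathcal S}(n)\mathbf u(n)e(n\xi)\Big|\,dy\ll H^{1-\delta/5}N .$$

Fix $\delta$, $H$ and a continuous $g$. Along a further subsequence, all correlations of the two sequences $\overline{1_{\mathcal S}\mathbf u}$ and $g(T^nx)$ converge. The second sequence has spectral measure $\sigma_g$. The spectral measure of the first has total mass at most $1$. By the estimate above and the lower bound for the Fejér kernel, it gives mass $O(H^{-\delta/5})$ to every arc of length $1/H$.

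Let $\mathcal E$ be a union of at most $H^{\delta/10}$ such arcs. Apply Cauchy–Schwarz to the integers outside $\mathcal S$, and to the cross-spectral measure on $\mathcal E$ and on its complement. This gives
$$|\Lambda(g)|\ll(\delta^{1/2}+H^{-\delta/20})\|g\|_2+\sigma_g(\mathcal E^c)^{1/2}.$$
By continuity, this holds for all $g\in L^2(\bar\nu)$. If $g\in\mathcal H_0(\nu)$, we can choose $\mathcal E$ so that the last term tends to zero as $H\to\infty$. Letting $\delta\to0$ then gives $\Lambda(g)=0$.

### The remaining part

Here we use the argument of Kátai [K] and of Bourgain, Sarnak and Ziegler [BSZ].

Multiplication by an eigenfunction rotates spectral measures, so it preserves $\mathcal H_+(\nu)$. The same therefore holds for multiplication by any bounded function measurable with respect to the Kronecker $\sigma$-algebra $\mathcal Z$. After truncating and scaling, it suffices to treat $f\in\mathcal H_+(\nu)$ with $\mathbb E_\nu(|f|^2\mid\mathcal Z)\le1$.

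Let $\mathscr P$ be a finite set of primes that are large enough for Theorem 2, with $L=\sum_{p\in\mathscr P}1/p\ge1$. Along a further subsequence, the limits
$$\rho_{pq}=\lim\frac1N\sum_{n\le N/\max(p,q)}\delta_{(T^{pn}x,\,T^{qn}x)}$$
exist for all $p,q\in\mathscr P$. Each is $T^p\times T^q$-invariant, has mass $1/\max(p,q)$, and has marginals at most $\bar\nu$.

Let $g$ be continuous. By the Turán–Kubilius inequality, inserting the weight $L^{-1}\#\{p\in\mathscr P:p\mid n\}$ changes $\Lambda(g)$ by $O(L^{-1/2}\|g\|_2)$. Replacing $\mathbf u(pn)$ by $\mathbf u(p)\mathbf u(n)$ affects only multiples of $p^2$, and costs $O(L^{-1}\|g\|_2)$. Cauchy–Schwarz in $n$ now gives
$$|\Lambda(g)|\ll L^{-1/2}\|g\|_2+L^{-1}\Big(\sum_{p,q\in\mathscr P}\Big|\int g\otimes\bar g\,d\rho_{pq}\Big|\Big)^{1/2}.$$
Both sides are continuous in $g\in L^2(\bar\nu)$, so we may take $g=f$.

Restrict $\rho_{pq}$ to pairs of $\nu$-generic points. The restricted measure is invariant, and its marginals are at most $\nu$. By Theorem 2, the terms with $p\ne q$ vanish.

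For $p=q$, the restricted measure is carried by the diagonal. Its marginal has mass at most $1/p$ and has a $T^p$-invariant density with respect to $\nu$. Such a density is $\mathcal Z$-measurable, so this term is at most $1/p$.

Therefore $|\Lambda(f)|\ll L^{-1/2}$. Since $L$ can be arbitrarily large, $\Lambda(f)=0$. This proves Theorem 1. ∎
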